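\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bchi}{\overline{\chi}}
\newcommand{\bP}{\overline{P}}
\newcommand{\bj}{\overline{\jmath}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\af}{\alpha_{\mathrm f}}
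\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rRe}{Re}

\begin{document}

\title{Spectral Renormalization and the Casimir--Polder Law in\\
Non-relativistic Quantum Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Casimir--Polder law in the standard model of non-relativistic
quantum electrodynamics. If a diatomic system dissociates into two neutral
atoms with non-degenerate ground states, then their interaction energy at
distance $R$ is $-CR^{-7}+O(R^{-15/2+\epsilon})$, where $C$ is the constant
predicted by Casimir and Polder and by Feinberg and Sucher. There is no dipole
approximation and no expansion in the charge. The main tool is a limiting
absorption principle at the ground state energy, which is carried along the
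renormalization flow by the Feshbach--Schur map.
\end{abstract}

\section{Introduction}\label{sec-I}

In non-relativistic quantum electrodynamics (QED), two atoms with static nuclei
are described by the Hamiltonian
\begin{equation}\label{HR}
H(R)=\sum_{i=1}^N\Big(\frac12 v_i^2+g\,S_i\cdot B(x_i)\Big)+V_R(x)+H_f,
\qquad v_i=-i\nabla_{x_i}+gA(x_i),
\end{equation}
on the product $\cH_p\otimes\cF$ of the electron space and the photon Fock
space. Here $R$ is the distance between the nuclei; the remaining symbols are
defined below. We determine how the energy $E(R):=\inf\sigma(H(R))$ approaches
its limit as $R\to\infty$.

Without the quantized field, the answer is London's attraction $-C R^{-6}$. In
1948 Casimir and Polder \cite{CP} found, by fourth order perturbation theory in
the dipole approximation, that the transverse photons cancel this term and leave
an attraction of order $R^{-7}$. Feinberg and Sucher \cite{FS} argued that its
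coefficient is a universal quadratic expression in the electric and magnetic
polarizabilities of the atoms.

To our knowledge it has remained an open problem to derive this law from
\eqref{HR}, at any fixed $g\neq0$. There are two obstacles. The effect is much
smaller than the radiative corrections to the energy of each atom, so these must
be subtracted to all orders in $g$. Moreover, the ground state energy of a
dressed atom lies at the edge of its continuous spectrum. Ordinary perturbation
theory in $1/R$ is therefore not available, and the polarizabilities themselves
are boundary values of a resolvent.

We now fix the notation. We put $\hbar=c=1$, take the electron mass to be $1$
and use Heaviside--Lorentz units. The electron charge is $-g$, so that the
fine-structure constant is $\af=g^2/4\pi$. The nuclei have charges $Z_1g$, $Z_2g$
with $Z_j\in\mathbb N$, and positions $R_1$, $R_2$ with $|R_1-R_2|=R$. There are
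$N=Z_1+Z_2$ electrons, and
\[
V_R(x)=\frac{g^2}{4\pi}\Big(\sum_{i<i'}\frac1{|x_i-x_{i'}|}
-\sum_{i,j}\frac{Z_j}{|x_i-R_j|}+\frac{Z_1Z_2}{R}\Big).
\]
We treat two cases together. In the first, $\cH_p$ is the antisymmetric subspace
of $L^2(\RR^3;\CC^2)^{\otimes N}$ and $S_i$ is the spin of the $i$-th electron.
In the second, the \emph{spinless} case, $\cH_p=L^2(\RR^{3N})$ and $S_i=0$.

The space $\cF$ is the Fock space over $\fh=L^2(\RR^3;\CC^3)$, and
$H_f=d\Gamma(|k|)$. As in \cite{LL2}, we keep the longitudinal modes, which are
not coupled to anything. With $\Phi(f)=a^*(f)+a(f)$, the fields are
$A_\mu(y)=\Phi(G_{\mu,y})$ and $B=\curl A$, where
\begin{equation}\label{G}
G_{\mu,y}(k)=\frac{\kappa(k)\,e^{-ik\cdot y}}{(2\pi)^{3/2}\sqrt{2|k|}}
\Big(e_\mu-\frac{k_\mu k}{|k|^2}\Big),\qquad \mu=1,2,3 .
\end{equation}
The ultraviolet cut-off $\kappa\in C_0^\infty(\RR^3)$ is real, radial, and equal
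to $1$ near $k=0$. All Hamiltonians are defined by their closed quadratic forms.
The standard facts we need are collected in the Supplement.

For $j=1,2$ let $\cE_j(N')$ be the bottom of the spectrum of the analogous
Hamiltonian with $N'$ electrons and the single nucleus $Z_j$, placed at the
origin. Let $\cE_0(N')$ be the same quantity without a nucleus. We write
$H^{(j)}$ for the Hamiltonian of the neutral atom ($N'=Z_j$) and
$E^{(j)}=\cE_j(Z_j)$. We make the two assumptions that are customary in the
theory of van der Waals forces.
\begin{itemize}
\item[(A)] \emph{Dissociation into neutral atoms.} If $N_0+N_1+N_2=N$ and
$(N_1,N_2)\neq(Z_1,Z_2)$, then
$\cE_0(N_0)+\cE_1(N_1)+\cE_2(N_2)>E^{(1)}+E^{(2)}$.
\item[(B)] \emph{Non-degeneracy.} $\dim\ker(H^{(j)}-E^{(j)})\le1$ for $j=1,2$.
\end{itemize}
The electric and magnetic dipole moments of an atom are
\[
\sd=-g\sum_i x_i,\qquad \sm=-g\sum_i\Big(\frac12x_i\times v_i+S_i\Big).
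\]
If $\psi$ is a normalized ground state of $H^{(j)}$, the static polarizabilities
of the dressed atom are
\begin{equation}\label{pol}
\begin{aligned}
\alpha_j&=2\la \sd_3\psi,(H^{(j)}-E^{(j)})^{-1}\sd_3\psi\ra,\\
\beta_j&=2\la \sm_3\psi,(H^{(j)}-E^{(j)})^{-1}\sm_3\psi\ra
-\frac{g^2}{6}\sum_i\la\psi,|x_i|^2\psi\ra .
\end{aligned}
\end{equation}

\begin{theorem}\label{main}
Let $g>0$ be arbitrary and assume {\rm(A)} and {\rm(B)}. Then both atoms have
ground states, the numbers \eqref{pol} are finite, and for every $\epsilon>0$,
as $R\to\infty$,
\begin{equation}\label{law}
E(R)=E^{(1)}+E^{(2)}
-\frac{23(\alpha_1\alpha_2+\beta_1\beta_2)-7(\alpha_1\beta_2+\beta_1\alpha_2)}
{64\pi^3R^7}+O\big(R^{-15/2+\epsilon}\big).
\end{equation}
\end{theorem}

The polarizabilities in Gaussian units are $\alpha_j/4\pi$ and $\beta_j/4\pi$,
which turns $23/64\pi^3$ into the familiar $23/4\pi$. In the weak coupling
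regime of \cite{BFS2,FGS}, where the cut-off is a fixed multiple of the Rydberg
energy, we obtain a statement without hypotheses.

\begin{corollary}\label{cor}
Let $\kappa(k)=\kappa_0(k/\af^2)$ with $\kappa_0$ fixed, and let $g>0$ be
sufficiently small. Then \eqref{law} holds for two spinless hydrogen atoms, and
for two helium atoms with spin and Fermi statistics. In both cases
$R^7(E(R)-2E^{(1)})$ has a strictly negative limit.
\end{corollary}

\begin{remark}
Conditions like (A) and (B) are needed on physical grounds: ions attract like
$R^{-1}$, and permanent magnetic moments like $R^{-3}$. We do not verify them
for large $g$. The remainder in \eqref{law} is not claimed to be uniform in $g$,
so the theorem does not describe the crossover from $R^{-6}$ to $R^{-7}$.
\end{remark}

For Schr\"odinger operators, London's law was established by Morgan and Simon
\cite{MoSi} and, for many atoms, by Anapolitanos and Sigal \cite{AS}; Lieb and
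Thirring \cite{LT} proved a universal upper bound. The work closest to ours is
that of Miyao and Spohn \cite{MS}. They derived an $R^{-7}$ law for two spinless
hydrogen atoms, at every value of the charge, from a formal expansion of a path
integral. Koppen \cite{Ko} studied the coefficients of low order in the
perturbation series. Miyao \cite{Mi} proved an $R^{-7}$ law for a quadratic
model, in which the coupling is taken in the dipole approximation and the
Coulomb potentials are replaced by harmonic ones.

One step of our method resembles an idea of Fr\"ohlich, Griesemer and Sigal \cite{FGS}.
They showed that, after a generalized Pauli--Fierz transform, the limiting
absorption principle (LAP) is passed from one photon energy scale to the next by
the Feshbach--Schur map of \cite{BFS1}. Their LAP concerns an open interval above
the ground state energy, for small $g$ (see \cite{BF} for estimates that are
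uniform at low energies). We propagate a LAP \emph{at} the
ground state energy, with electron currents as weights and with no restriction
on $g$. It is stated in Theorem \ref{LAP}. We organize the flow by adding one
shell of photon momenta at a time, as in \cite{Pi,BFP}.

The proof splits the field smoothly at an energy $\rho$ slightly larger than
$1/R$. Photons above $\rho$ do not connect the atoms, up to errors smaller than
any power of $1/R$, and so they merely dress each atom (Section \ref{sec-III}).
For photons below $\rho$, the Pauli--Fierz transform removes the Coulomb
interaction between the atoms and leaves a coupling of size $\rho^2$ (Section
\ref{sec-II}). The dressed atoms have gaps of order $\rho$ only, but the LAP shows
that they respond to this coupling as if their gaps were of order one (Section
\ref{sec-IV}). A second order trial state then gives the energy with an error of
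order about $\rho^{15/2}$ (Sections \ref{sec-V} and \ref{sec-VI}).

Constants $C,c>0$ may depend on $g,\kappa,Z_1,Z_2$ and on the exponents $m$ and
$\epsilon$ below, but not on $R$ or on the scales. We write $O(\rho^\infty)$ for
a quantity that is $O(\rho^m)$ for all $m$, and similarly $O(R^{-\infty})$.

\section{Infrared Scales and the Pauli--Fierz Transform}\label{sec-II}

Let $\kappa$ vanish for $|k|\ge\Lambda$ and put $\rho_n=2^{-n}\Lambda$. Fix a
smooth non-decreasing function $\bchi$, equal to $0$ on $[0,1]$ and to $1$ on
$[2,\infty)$, and set
\[
\bchi_n(k)=\bchi(|k|/\rho_n),\qquad \chi_n^2=1-\bchi_n^2,\qquad
\zeta_n=(\bchi_n^2-\bchi_{n-1}^2)^{1/2}.
\]
We replace $\fh$ by $\bigoplus_{n\ge1}\fh_n$, where
$\fh_n=L^2(\{\rho_n\le|k|\le4\rho_n\};\CC^3)$ is the $n$-th \emph{shell}, and we
replace $G$ by $\bigoplus_n\zeta_nG$. Since $\sum_n\zeta_n^2=1$ for
$0<|k|\le\Lambda$, this only adds and removes uncoupled modes (see Supplement).
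In the same sense the shells $1,\dots,n$, called \emph{hard}, are equivalent to
a single field with coupling $\bchi_nG$. The remaining shells, called
\emph{soft}, are equivalent to a field with coupling $\chi_nG$. From now on the
variable $k$ includes the shell and polarization labels.

Let $H$ be any of the Hamiltonians of Section \ref{sec-I}, with $R\ge1$. Let
$H_n$ be the Hamiltonian that contains only the hard shells, $\cH_n$ its Hilbert
space, and $H_f^s$ the energy of the soft photons. Tensoring with the vacuum
$\Omega$ embeds $\cH_n$ in $\cH_{n+1}$ and in the full space. The Coulomb
potential is infinitesimally form bounded by $-\Delta$. Hence \eqref{S1} gives
\begin{gather}
c(-\Delta+H_f)-C\le H_n+H_f^s\le C(-\Delta+H_f+1),\qquad 0\le n\le\infty,
\label{coer}\\
\pm(H-H_n-H_f^s)\le C\rho_n^{1/2}(-\Delta+H_f+1).\label{crude}
\end{gather}

Now consider one atom, with its nucleus at the origin. Put
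$|x|_\infty=\max_i|x_i|$ and $\cG_\ell=\{|x|_\infty\le\ell\}$, and let $\Pi_\ell$
be the characteristic function of the complement of $\cG_\ell$. By a
\emph{current} we mean an expression
\[
J=h_0(x)+\sum_ih_i(x)\cdot v_i,\qquad |h_0|,|h_i|\le1+|x|_\infty,
\]
that commutes with permutations of the electrons. The coefficients are complex,
and $h_0$ may act on the spins. We call $J$ \emph{bounded} if $|h_0|,|h_i|\le1$.
On $\cH_n$ the velocities $v_i$ contain only the hard field, and we write $J_n$
when this needs emphasis.

We transform the shells $n+1,\dots,n'$, where $n<n'\le\infty$. We use the
multipolar gauge of Power, Zienau and Woolley \cite{PZ,Wo}, cut off at large $x$
in the spirit of \cite{Si,FGS}. Let $G^s$, $B^s$ and $H^s_f$ refer to these
shells. Put $\rho=\rho_n$, so that $|k|\le2\rho$ on them, and let
$1\le\ell\le\rho^{-1}$. Define
\begin{equation}\label{eta}
f_y=\int_0^1y\cdot G^s_{ty}\,dt,\qquad
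\eta_y=G^s_y-\nabla_yf_y=-y\times\int_0^1t\,(\curl G^s)_{ty}\,dt .
\end{equation}
Vector operations refer to the index $\mu$ in \eqref{G}. Let
$\theta(y)=\theta_0(|y|/\ell)$, where $\theta_0$ is smooth, equals $1$ on $[0,1]$
and vanishes on $[2,\infty)$. Set
\[
F=\sum_i\theta(x_i)f_{x_i},\qquad U=e^{-ig\Phi(F)},\qquad
\tilde\eta=G^s-\nabla(\theta f),\qquad \hat\eta=\theta\eta .
\]
We define $W=L+Q+Y$ by
\begin{equation}\label{W}
\begin{gathered}
L=g\sum_i\Big(\tfrac12v_i\cdot\Phi(\tilde\eta_{x_i})
+\tfrac12\Phi(\tilde\eta_{x_i})\cdot v_i+S_i\cdot B^s(x_i)\Big)+g\Phi(-i|k|F),\\
Q=\frac{g^2}2\sum_i\Phi(\tilde\eta_{x_i})^2,\qquad
Y=g^2\big\||k|^{1/2}F\big\|^2 .
\end{gathered}
\end{equation}
Here $v_i$ contains only the hard field, and $Y$ is a function of $x$. The
\emph{truncated} interaction $\hat W=\hat L+\hat Q+Y$ is defined by the same
formulas with $\hat\eta$ in place of $\tilde\eta$.

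\begin{lemma}\label{lem-PF}
\begin{itemize}
\item[(i)] $U^*H_{n'}U=H_n+H_f^s+W$, and $W=\hat W$ on states supported in
$\cG_\ell$.
\item[(ii)] $|\hat\eta_y(k)|\le C\ell|k|^{1/2}$,
$|\tilde\eta_y(k)|+|\nabla_y\tilde\eta_y(k)|\le C|k|^{-1/2}$,
$\|F\|\le C\ell\rho$ and $0\le Y\le C\ell^2\rho^3$. Moreover,
\[
\hat L=\int\big(J(k)\,a^*(k)+J(k)^*a(k)\big)\,dk,
\]
where $J(k)$ and its formal adjoint $J(k)^*$ are bounded currents multiplied by
$C\ell|k|^{1/2}$.
\item[(iii)] If $\psi$ is a rotation invariant vector in the form domain of
$H_n$, then $\la\psi,J(k)\psi\ra=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\overline{G_y(k)}=G_y(-k)$, all scalar products among $G^s$, $F$ and
their derivatives are real. The corresponding field operators therefore commute.
So $U^*(-i\nabla_{x_i})U=-i\nabla_{x_i}-g\Phi(\nabla_{x_i}F)$, while $A$ and $B$
are unchanged. Together with \eqref{S2} this gives (i).

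By \eqref{eta}, for $|y|\le2\ell$ we have
$|k||f_y|+|\eta_y|\le C\ell|k|^{1/2}$ and $|\nabla_y\eta_y|\le C|k|^{1/2}$. Also
$|\curl G^s|\le C|k|^{1/2}$ and
$\tilde\eta=\theta\eta+(1-\theta)G^s-f\nabla\theta$. This gives (ii).

The operator $\hat L$ commutes with rotations. Hence on each shell
$k\mapsto\la\psi,J(k)\psi\ra$ is a rotation covariant vector field, and such a
field is parallel to $k$. By \eqref{G} it is also orthogonal to $k$. This proves
(iii).
\end{proof}

For two atoms, suppose that $Z_j$ specified electrons lie within distance
$\ell\le R/4$ of $R_j$, for $j=1,2$. Let $F^j$ be the function $F$ of atom $j$,
translated to $R_j$. The transform generated by $F^1+F^2$ produces one copy of
\eqref{W} for each atom, and in addition the cross term
$2g^2\rRe\la F^1,|k|F^2\ra$. This term cancels the Coulomb interaction $V_{12}$
between the two atoms.

\begin{lemma}\label{lem-cancel}
Let $n'=\infty$ and $\rho R\ge1$, and suppose that $\kappa=1$ for $|k|\le2\rho$.
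Then for all configurations as above and every $m$,
\[
\big|V_{12}+2g^2\rRe\la F^1,|k|F^2\ra\big|\le C\ell^2(\rho R)^{-m}.
\]
\end{lemma}

\begin{proof}
Write $x_i=R_j+y_i$ for the electrons of atom $j$ and put
\[
\pi_j(k)=-g\sum_iy_i\int_0^1e^{-ik\cdot(R_j+ty_i)}dt,\qquad
\varrho_j(k)=g\sum_i\big(e^{-ik\cdot R_j}-e^{-ik\cdot x_i}\big).
\]
Then $ik\cdot\pi_j=-\varrho_j$. Because the atom is neutral, $\varrho_j$ is the
Fourier transform of its charge distribution. Thus
\[
V_{12}=\int\frac{\overline{\varrho_1}\varrho_2}{|k|^2}\frac{d^3k}{(2\pi)^3},
\qquad
2g^2\rRe\la F^1,|k|F^2\ra=\int\chi_n^2\Big(\overline{\pi_1}\cdot\pi_2
-\frac{\overline{\varrho_1}\varrho_2}{|k|^2}\Big)\frac{d^3k}{(2\pi)^3},
\]
where the first integral is understood as a Fourier transform of a distribution.
In the sum, $\pi_1$ and $\pi_2$ are paired by the multiplier $\chi_n^2$, and
$\varrho_1$ and $\varrho_2$ by $\bchi_n^2|k|^{-2}$. Both multipliers are smooth
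symbols, and by scaling their kernels are $O((\rho|y|)^{-m})$ for
$\rho|y|\ge1/2$. In position space, $\pi_j$ and $\varrho_j$ are measures of total
variation at most $C\ell$, supported within distance $\ell$ of $R_j$. The bound
follows.
\end{proof}

\section{Localization of Photons and Electrons}\label{sec-III}

We first show that distant groups of electrons may be given independent hard
fields. Photon localization of this kind goes back to \cite{DG,GLL,LL1}. We need
errors of arbitrarily high order, and obtain them from partitions of unity that
vanish to high order.

Let $O_0,O_1,O_2\subset\RR^3$ be sets at mutual distance at least $D$, each
containing a unit ball. Divide the electrons into three groups, which may be
empty. Consider the states in which group $b$ lies in $O_b$ for each $b$, with
the statistics imposed within each group. Let $\cE$ be the infimum of the energy
over these states. Let $\cE'$ be the same infimum when each group is coupled to
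its own copy of the hard field. The soft field is either common to all groups in
both problems, or absent from both.

\begin{lemma}\label{lem-photon}
If $\rho=\rho_n$ is small and $\rho D\ge1$, then
$|\cE-\cE'|\le C\rho^{-1}(\rho D)^{-m}$ for every $m$.
\end{lemma}

\begin{proof}
Realize the hard field on $\fh=L^2(\RR^3;\CC^3)$ with coupling $\bchi_nG$. The
modes with $|k|\notin[\rho,\Lambda]$ are uncoupled. So we may replace $|k|$ by a
smooth radial function $w\ge\rho/2$ that equals $|k|$ on $[\rho,\Lambda]$, is
constant for $|k|\le\rho/2$ and for $|k|\ge2\Lambda$, and obeys
$|\partial^\gamma w|\le C_\gamma|k|^{1-|\gamma|}$ for $|\gamma|\ge1$. In position
space $w$ is a constant plus convolution with a function $\check w$. A dyadic
decomposition in $k$ gives
\begin{equation}\label{mom}
\int|y|^p|\check w(y)|\,dy\le C_p\,\rho^{1-p},\qquad p\ge2 .
\end{equation}

Let $t:\RR^3\to[0,1]$ have Lipschitz constant $8/D$. Put
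$\vartheta=\frac\pi2t^m$, $j=\cos\vartheta$ and $\bj=\sin\vartheta\ge t^m$. The
operator $w-jwj-\bj w\bj$ has the kernel
$\check w(y-y')\,(1-\cos(\vartheta(y)-\vartheta(y')))$, and
\[
|\vartheta(y)-\vartheta(y')|\le C\big(t(y)^{m-1}|y-y'|/D+(|y-y'|/D)^m\big).
\]
By Schur's test, \eqref{mom} and Young's inequality, the form of this operator is
dominated by the function
\[
C\rho\big(t^{2m-2}(\rho D)^{-2}+(\rho D)^{-2m}\big)
\le\tfrac12\rho\,t^{2m}+C\rho(\rho D)^{-2m}.
\]
Since $\bj w\bj\ge\frac12\rho\,t^{2m}$, we conclude that
\begin{equation}\label{jwj}
jwj\le w+C\rho(\rho D)^{-2m}.
\end{equation}

Let $j_b$ be the function $j$ that belongs to
$t_b=\min\{1,(8\dist(y,O_b)/D-1)_+\}$. The supports of the $j_b$ are at least
$D/2$ apart. So $\|j_bwj_{b'}\|\le C\rho(\rho D)^{-2m}$ for $b\ne b'$, by
\eqref{mom}. Inequality \eqref{jwj} applies to each $j_b$, and also to
$\sum_bj_b$, which belongs to $\min_bt_b$. Define the contraction
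$q:\fh\to\fh'=\fh\oplus\fh\oplus\fh$ by $qf=(j_bf)_b$, and let
$w'=w\oplus w\oplus w$. With $\varepsilon=C(\rho D)^{-2m}$ we have shown that
\[
q^*w'q\le(1+\varepsilon)w,\qquad qwq^*\le(1+\varepsilon)w' .
\]
Let $f$ be a component of $\bchi_nG_y$ or of its curl, with $y\in O_b$, and let
$f'\in\fh'$ be $f$ placed in the $b$-th summand. Differentiation in $k$ shows
that, in position space, the norm of $f$ outside the ball of radius $D/8$ around
$y$ is at most $C(\rho D)^{-2m}$. Hence
$\|qf-f'\|+\|q^*f'-f\|\le\varepsilon$.

The map $I=(q,(1-q^*q)^{1/2}):\fh\to\fh'\oplus\fh$ is an isometry, and
\[
\|If-f'\oplus0\|^2=2\|f'\|^2-2\rRe\la qf,f'\ra\le C\varepsilon .
\]
Let $u$ be a normalized state with energy close to $\cE$. We use $\Gamma(I)u$ as
a trial state for $\cE'$, treating the last summand $\fh$ as uncoupled modes of
energy zero. By \eqref{S1} and \eqref{S3}, its energy exceeds that of $u$ by at
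most $C\varepsilon^{1/2}\la u,(-\Delta+H_f+N_f+1)u\ra$. Here $H_f$ is the modified
field energy, and $N_f\le2\rho^{-1}d\Gamma(w)$ counts the hard photons. The bound
\eqref{coer} holds for the modified field as well, so
$\cE'\le\cE+C\varepsilon^{1/2}\rho^{-1}$. The same argument with $q^*$ in place
of $q$ gives the opposite inequality.
\end{proof}

For $H(R)$ and $\ell\le R/4$, we let $\cG_\ell$ denote the set of configurations
with $Z_j$ electrons within distance $\ell$ of $R_j$, for $j=1,2$.

\begin{lemma}\label{lem-cluster}
Assume {\rm(A)}. There are $\delta,\ell_0>0$ such that the following hold for
states that vanish on $\cG_\ell$, $\ell\ge\ell_0$.
\begin{itemize}
\item[(i)] $H(R)\ge E^{(1)}+E^{(2)}+2\delta$, if $R\ge4\ell$.
\item[(ii)] For each neutral atom, $H_n\ge\inf\sigma(H_n)+\delta$ for all large
$n$, including $n=\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $D=\ell/(5N+10)$. For $1\le p\le N+1$ and $\tau:\{1,\dots,N\}\to\{0,1,2\}$,
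let $X_{p,\tau}$ be the set of configurations with
\[
|x_i-R_{\tau(i)}|\le5pD\ \text{ if }\tau(i)\neq0,\qquad
\min_j|x_i-R_j|\ge5(p+1)D\ \text{ if }\tau(i)=0 .
\]
By the pigeonhole principle these sets cover $\RR^{3N}$. Normalize the functions
$(1-\dist(x,X_{p,\tau})/D)_+$, with the distance taken in $|\cdot|_\infty$, so
that their squares sum to one. The error in the IMS formula \eqref{IMS} is then
$O(D^{-2})$.

Each localized state has the form required in Lemma \ref{lem-photon}, with groups
$\tau^{-1}(b)$ of sizes $N_b$. We drop the Coulomb interaction between the three
clusters, which is $O(D^{-1})$. We remove the soft field by \eqref{crude}, with
$\rho_n$ comparable to $D^{-1/2}$, and apply Lemma \ref{lem-photon}. The energy
of the localized state is then at least
$\cE_0(N_0)+\cE_1(N_1)+\cE_2(N_2)-o(1)$ as $D\to\infty$. If
$(N_1,N_2)=(Z_1,Z_2)$, the localizing function is supported in $\cG_\ell$, so the
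localized state is zero. Now (A) gives (i).

The same argument with one nucleus gives (ii) for $n=\infty$, with $2\delta$ in
place of $\delta$; here one uses (A) with the other atom kept neutral. By
\eqref{crude}, (ii) follows for large $n$.
\end{proof}

\begin{lemma}\label{lem-IMS}
Let $H$ be a Hamiltonian to which \eqref{IMS} applies. Suppose that $H\ge\cE$ on
states supported in $\cG_\ell$, and that $H\ge\cE+\delta$ on states that vanish
on $\cG_{\ell/2}$. Then for every $m$ there is a function $\bj$, equal to $0$ on
$\cG_{\ell/2}$ and to $1$ outside $\cG_\ell$, such that
\begin{equation}\label{agmon}
H-\cE\ge\tfrac12\bj(H-\cE)\bj-C\ell^{-2m}\ge-C\ell^{-2m},
\qquad C=C(m,\delta,N).
\end{equation}
\end{lemma}

\begin{proof}
Let $t=\min\{1,2\dist(x,\cG_{\ell/2})/\ell\}$ and $\vartheta=\frac\pi2t^m$. Apply
\eqref{IMS} to $j=\cos\vartheta$ and $\bj=\sin\vartheta$. We have
$j(H-\cE)j\ge0$, $\ \bj(H-\cE)\bj\ge\delta t^{2m}$, and
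$\frac12|\nabla\vartheta|^2\le Ct^{2m-2}\ell^{-2}
\le\frac\delta2t^{2m}+C\ell^{-2m}$.
\end{proof}

For a neutral atom we put $E_n=\inf\sigma(H_n)$ and $K_n=H_n-E_n$. We apply
\eqref{agmon} with $\cE=E_n$, and then \eqref{coer} to $\bj u$. This gives, for
all large $n$ and $\ell$,
\begin{equation}\label{decay}
\|\Pi_\ell u\|^2+\sum_i\|\Pi_\ell v_iu\|^2
\le C\big(\la u,K_nu\ra+\ell^{-2m}\|u\|^2\big).
\end{equation}
In particular, if $\psi_n$ is a normalized ground state of $H_n$, then uniformly
in $n$ and in the current $J$,
\begin{equation}\label{tails}
\|J\psi_n\|\le C,\qquad\|\Pi_\ell J\psi_n\|=O(\ell^{-\infty}).
\end{equation}

\section{The Renormalization Group and the Limiting Absorption Principle}
\label{sec-IV}

In this section $H$ is the Hamiltonian of one of the neutral atoms,
$E=\inf\sigma(H)$, and (A) and (B) are assumed. One step of the flow adds the
shell $n+1$. We use Lemma \ref{lem-PF} with $n$ large, $n'=n+1$, $\rho=\rho_n$
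and $\ell=\rho^{-1/8}$. On $\cH_{n+1}$ we define
\[
K=K_n+H_f^s,\qquad\|u\|_\rho=\|(K+\rho)^{1/2}u\|,\qquad
\|u\|_+=\|(K+1)^{1/2}u\|\le\rho^{-1/2}\|u\|_\rho .
\]
The number $N_f$ of photons in the new shell obeys $N_f\le2\rho^{-1}H_f^s$.

\begin{lemma}\label{lem-W}
Let $u,w$ be in the form domain, and let $w$ have at most one photon in the new
shell. Then
\begin{equation}\label{Wb}
|\la u,Wu\ra|\le C\rho^{1/2}\|u\|_\rho^2,\qquad
|\la u,Ww\ra|\le C\rho\,\|u\|_\rho\|w\|_+ .
\end{equation}
\end{lemma}

\begin{proof}
At a configuration $x$, the coupling functions in \eqref{W} have $L^2$-norms at
most $Cb(x)$, where $b=\ell\rho^2+\rho\Pi_\ell$. By \eqref{coer} and
\eqref{decay},
\[
\|bu\|+\sum_i\|bv_iu\|\le C(\ell\rho^{3/2}+\rho)\|u\|_\rho\le C\rho\|u\|_\rho .
\]
With \eqref{S1} this gives
$|\la u,Lu\ra|\le C\rho\|u\|_\rho\|(N_f+1)^{1/2}u\|\le C\rho^{1/2}\|u\|_\rho^2$.
If we let the field operators act on $w$ and $v_iw$, it gives the second bound
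for $L$. For $Q+Y$ use $\|(Q+Y)w\|\le C\rho^2\|w\|$ and
$0\le Q+Y\le C\rho^2(N_f+1)$.
\end{proof}

The next result provides the initial condition for the flow without any
smallness of $g$.

\begin{proposition}\label{gap}
For all large $n$, the operator $K_n$ has a simple eigenvalue $0$, and the rest
of its spectrum lies in $[\rho_n/2,\infty)$.
\end{proposition}

\begin{proof}
Let $0=\gamma_{n,1}\le\gamma_{n,2}\le\dots$ be the min-max values of $K_n$. Those
of $K$ are $\min\{\gamma_{n,p},\rho_{n+1}\}$. So Lemma \ref{lem-PF}(i) and
\eqref{Wb} give, uniformly in $p$,
\begin{equation}\label{flow}
E_{n+1}=E_n+O(\rho_n^{3/2}),\qquad
\gamma_{n+1,p}=\min\{\gamma_{n,p},\rho_{n+1}\}+O(\rho_n^{3/2}).
\end{equation}
Hence there is $n_0$ such that the inequality $\gamma_{n,p}\ge\rho_n/2$, once
true for some $n\ge n_0$, remains true for all larger $n$. We may assume
$\rho_{n_0}\le\delta$.

We claim that this inequality holds for $n=n_0$ and some $p$. We use the usual
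discretization of a field without soft modes. Confine the electrons to $\cG_r$,
and replace $|k|$ by a step function $w\ge\rho_n$ that is uniformly close to it.
The coupling functions with $|x_i|\le r$ form a compact set. So they are
uniformly close to their projections onto a finite dimensional $w$-invariant
subspace $\mathfrak k$, and we replace them by these projections. These changes
are arbitrarily small relative to the form $K_n+1$. The new operator is the sum
of an operator with compact resolvent and of $d\Gamma(w|_{\mathfrak k^\perp})$,
acting on different tensor factors. Its essential spectrum lies at least $\rho_n$
above its infimum. Therefore $K_n\ge\frac34\rho_n$, up to an operator of finite
rank, on states supported in $\cG_r$. By \eqref{IMS} and Lemma
\ref{lem-cluster}(ii), the same holds on all states with an additional error
$O(r^{-2})$. Taking $r$ large proves the claim.

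Let $\nu+1$ be the least $p$ for which the inequality eventually holds. Then
$\nu\ge1$, and $\gamma_{n,\nu}<\rho_{n+1}$ for all $n\ge n_0$. Summing
\eqref{flow} from $n$ to $\infty$ gives $\gamma_{n,\nu}=O(\rho_n^{3/2})$. For
large $n$, let $P_n$ be the spectral projection of $K_n$ onto its $\nu$ lowest
eigenvalues, and let $u\in\Ran P_n$ be normalized. By \eqref{Wb}, the expectation
of $K_{n+1}$ in $U(u\otimes\Omega)$ is $O(\rho_n^{3/2})$. So this vector is
within $C\rho_n^{1/4}$ of $\Ran P_{n+1}$. Moreover
\begin{equation}\label{U1}
\|(U-1)(u\otimes\Omega)\|\le C\ell\rho\,\|u\|\qquad\text{for all }u\in\cH_n .
\end{equation}
As the ranks are equal, $\|P_{n+1}-P_n\|\le C\rho_n^{1/4}$. Thus $P_n$ converges
to a projection of rank $\nu$. By \eqref{crude} and the lower semicontinuity of
the form of $H-E$, its range consists of ground states of $H$. Now (B) gives
$\nu=1$.
\end{proof}

Let $\psi_n$ and $\psi$ be the normalized ground states of $H_n$ and $H$, and let
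$\bP_n$ and $\bP_\infty$ project onto their orthogonal complements. These states
are simple, and $SU(2)$ has no non-trivial one-dimensional representation. So
they are rotation invariant. They are also eigenvectors of the parity. For a
current $J$ we put
\[
\phi_n(J)=K_n^{-1}\bP_nJ_n\psi_n .
\]
The gap alone gives only $\|\phi_n(J)\|\le C\rho_n^{-1}$.

\begin{theorem}[LAP at the ground state energy]\label{LAP}
For every current $J$, the vector $\phi(J)=(H-E)^{-1}\bP_\infty J\psi$ exists.
With a suitable choice of phases, and uniformly in $J$ and in large $n$,
\begin{gather}
\|(K_n+1)^{1/2}\phi_n(J)\|\le C,\label{LAP1}\\
\|J_n\psi_n-J\psi\|+\|\phi_n(J)-\phi(J)\|\le C\rho_n^{1/2}.\label{LAP2}
\end{gather}
In particular, for currents $J$ and $J'$, the function
$z\mapsto\la J\psi,(H-z)^{-1}\bP_\infty J'\psi\ra$ is Lipschitz continuous on the
closed half-plane $\rRe z\le E$.
\end{theorem}

\begin{proof}
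Let $M_n=1+\sup_J\|(K_n+1)^{1/2}\phi_n(J)\|$. This is finite by \eqref{tails} and
Proposition \ref{gap}. We compare $M_{n+1}$ with $M_n$. Put
\[
K'=U^*K_{n+1}U=K+W-(E_{n+1}-E_n),\qquad\Psi=\psi_n\otimes\Omega,\qquad
\bP=1-|\Psi\ra\la\Psi| .
\]

\emph{The Feshbach--Schur map.} On $\Ran\bP$ we have $K\ge\rho/2$. By \eqref{Wb}
and \eqref{flow} it follows that $\bP K'\bP\ge\frac14(K+\rho)$ there. So
$T=(\bP K'\bP)^{-1}\bP$ is defined on the dual of the form domain, and
\begin{equation}\label{T1}
\|Tr\|_\rho\le4\sup_{\|u\|_\rho\le1}|\la u,r\ra|,\qquad
\|Tr\|_+\le4\rho^{-1}\|r\| .
\end{equation}
If $w\in\Ran\bP$, then $TKw-w=-T(K'-K)w$. If in addition $w$ has at most one new
photon, \eqref{Wb}, \eqref{flow} and \eqref{T1} give
\begin{equation}\label{T2}
\|TKw-w\|_+\le C\rho^{1/2}\|w\|_+ .
\end{equation}
The Feshbach--Schur identities for the projection onto $\Psi$ read
\begin{equation}\label{FS}
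\ker K'=\CC\Psi',\quad\Psi'=\Psi-TW\Psi,\qquad
K'Tr=r\quad\text{for }r\perp\Psi' .
\end{equation}
Indeed, a non-zero vector in $\ker K'$ cannot lie in $\Ran\bP$, and solving
$\bP K'\Psi'=0$ gives the formula for $\Psi'$. Further, $K'Tr-r$ is annihilated by
$\bP$, so it is a multiple of $\Psi$. It is orthogonal to $\Psi'$, while
$\la\Psi',\Psi\ra=1$. Hence it vanishes.

\emph{The ground state.} Let $\psi'=\Psi'/\|\Psi'\|$, and fix the phases by
$\psi_{n+1}=U\psi'$. By \eqref{Wb} and \eqref{T1},
$\|\Psi'-\Psi\|_\rho\le C\rho$. Hence
\begin{equation}\label{rough}
\|\psi'-\Psi\|_+\le C\rho^{1/2},\qquad\|(N_f+1)^{1/2}\psi'\|\le C .
\end{equation}
We improve the first bound by using $M_n$. Lemma \ref{lem-PF}(ii) and
\eqref{tails} give $\|W\Psi-\hat L\Psi\|\le C\ell^2\rho^3$. By Lemma
\ref{lem-PF}(iii), $J(k)\psi_n\perp\psi_n$. So the one-photon vector
$w=K^{-1}\hat L\Psi$ has the wave function
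\[
w(k)=(K_n+|k|)^{-1}K_n\,\phi_n(J(k)),
\]
and therefore $\|w\|_+\le C\ell\rho^2M_n$. Now \eqref{T1} and \eqref{T2} yield
\begin{equation}\label{fine}
\|\psi'-\Psi\|_+\le C\ell^2\rho^2M_n .
\end{equation}

\emph{The resolvent.} Let $J$ be a current. Then
$\tilde J:=U^*J_{n+1}U=J_n+g\sum_ih_i\cdot\Phi(\tilde\eta_{x_i})$. Outside
$\cG_\ell$, both $\tilde J\psi'$ and $J_n\Psi$ are $O(\rho^\infty)$, by
\eqref{tails}. On $\cG_\ell$ we have $|h_0|,|h_i|\le2\ell$ and
$\|\tilde\eta_{x_i}\|\le C\ell\rho^2$. So \eqref{rough} and \eqref{fine} give
\begin{equation}\label{Jdiff}
\|\tilde J\psi'-J_n\Psi\|\le C\ell^3\rho^2M_n .
\end{equation}
Let $\bP'=1-|\psi'\ra\la\psi'|$, $r=\bP'\tilde J\psi'$ and
$\phi=\phi_n(J)\otimes\Omega$. Then $K\phi=\bP J_n\Psi$, and hence
$\|r-K\phi\|\le C\ell^3\rho^2M_n$. Since $\ell^3\rho\le\rho^{1/2}$, we obtain
from \eqref{T1} and \eqref{T2} that $\|Tr-\phi\|_+\le C\rho^{1/2}M_n$. By
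\eqref{FS}, $U^*\phi_{n+1}(J)=\bP'Tr$. Also
$|\la\psi',Tr\ra|=|\la\psi'-\Psi,Tr\ra|\le C\rho^{1/2}M_n$, by \eqref{rough}.
Therefore
\begin{equation}\label{phidiff}
\|U^*\phi_{n+1}(J)-\phi_n(J)\otimes\Omega\|_+\le C\rho^{1/2}M_n .
\end{equation}
As $K'+1\le(1+C\rho^{1/2})(K+1)$, it follows that
\[
M_{n+1}\le(1+C\rho_n^{1/2})M_n .
\]
The product of these factors converges, which proves \eqref{LAP1}.

\emph{The limit.} By \eqref{U1}, \eqref{rough}, \eqref{Jdiff} and
\eqref{phidiff}, the sequences $\psi_n$, $J_n\psi_n$ and $\phi_n(J)$ converge at
the rate $\rho_n^{1/2}$. The first and the last are bounded in the form norm, so
they converge weakly in it. By \eqref{crude}, the limit of $\psi_n$ is a ground
state $\psi$. Testing against states with compact support in $x$ shows that the
limit of $J_n\psi_n$ is $J\psi$. By \eqref{crude} we can pass to the limit in the
weak equation $(K_n+H_f^s)\phi_n(J)=\bP_nJ_n\psi_n$. The limit $\phi(J)$ is
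orthogonal to $\psi$ and solves $(H-E)\phi(J)=\bP_\infty J\psi$. This proves
\eqref{LAP2}. The last assertion follows from the resolvent identity, because
$\|(H-z)^{-1}\bP_\infty J\psi\|\le\|\phi(J)\|$ for $\rRe z\le E$.
\end{proof}

\section{The Effective Hamiltonian of Two Atoms}\label{sec-V}

Fix a small $\epsilon>0$. For large $R$ put $\ell=R^\epsilon$, and choose $n$ so
that $\rho=\rho_n$ lies in $[R^{\epsilon-1},2R^{\epsilon-1})$. We write
$\tO(\rho^p)$ for $O(\ell^{C_0}\rho^p)$, where the exponent $C_0$ does not depend
on $\epsilon$.

Let $K^j$, $E_n^j$ and $\psi^j$ denote $K_n$, $E_n$ and $\psi_n$ for atom $j$, and
let $P^j=1-\bP^j$ project onto $\psi^j$. Each atom has its own hard field, and
both are coupled to a common soft field. Let $\hat W^j=L^j+Q^j+Y^j$ be the
truncated interaction of atom $j$, translated to $R_j$, with $n'=\infty$. (We drop
the hats on $L^j$ and $Q^j$.) For $X=\{1\}$, $\{2\}$ or $\{1,2\}$ define
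\[
K=K^1+K^2+H_f^s,\qquad\hat H_X=K+\sum_{j\in X}\hat W^j,\qquad
\hat E_X=\inf\sigma(\hat H_X),
\]
and let $\|u\|_+=\|(K+1)^{1/2}u\|$. By Lemma \ref{lem-PF}(ii),
\begin{equation}\label{Lb}
|\la u,L^ju\ra|\le2\int\|J^j(k)^*u\|\,\|a(k)u\|\,dk
\le C\ell\rho^{3/2}\|u\|_+\|(H_f^s)^{1/2}u\| ,
\end{equation}
and $0\le Q^j+Y^j\le C\ell^2\rho^3(H_f^s+1)$. So $\pm\hat W^j\le o(1)(K+1)$.

\begin{proposition}\label{reduce}
$E(R)-E^{(1)}-E^{(2)}
=\hat E_{\{1,2\}}-\hat E_{\{1\}}-\hat E_{\{2\}}+O(R^{-\infty})$.
\end{proposition}

\begin{proof}
Let $\cE$ be the infimum of $H(R)$ over states supported in $\cG_\ell$. The
components of $\cG_\ell$ are disjoint and are permuted into each other. So we may
restrict to one of them, keeping the statistics within each atom. On this
component we apply Lemma \ref{lem-photon} with $D=R/2$. Then we transform the soft
field with $F^1+F^2$, and use Lemmas \ref{lem-PF}(i) and \ref{lem-cancel}. Since
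$\rho R\ge R^\epsilon$, we obtain
\[
\cE=E_n^1+E_n^2+\hat\cE+O(R^{-\infty}),
\]
where $\hat\cE$ is the infimum of $\hat H_{\{1,2\}}$ over states supported in
this component.

We have $\hat\cE=o(1)$; for the upper bound, use a cut-off of
$\psi^1\otimes\psi^2\otimes\Omega$ as a trial state. Next, consider states that
vanish whenever all electrons are within $\ell/2$ of their nuclei. By
\eqref{decay}, $K\ge c>0$ on such states, and hence $\hat H_{\{1,2\}}\ge c/2$.
Lemma \ref{lem-IMS} now gives $\hat E_{\{1,2\}}=\hat\cE+O(R^{-\infty})$. By
\eqref{crude} we also have $\cE=E^{(1)}+E^{(2)}+o(1)$. So Lemmas
\ref{lem-cluster}(i) and \ref{lem-IMS} give $E(R)=\cE+O(R^{-\infty})$. Altogether,
\[
E(R)=E_n^1+E_n^2+\hat E_{\{1,2\}}+O(R^{-\infty}).
\]
The same argument for one atom, in which Lemmas \ref{lem-photon} and
\ref{lem-cancel} are not needed, gives
$E^{(j)}=E_n^j+\hat E_{\{j\}}+O(R^{-\infty})$.
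\end{proof}

We next discard the softest photons. Choose $n'$ such that $\rho'=\rho_{n'}$ lies
in $[\rho^{5/2},2\rho^{5/2})$. Let $\hat H'_X$ be defined like $\hat H_X$, but
with only the soft shells $n+1,\dots,n'$, and let $\hat E_X'$ be its infimum.
Then $\hat H_X=\hat H_X'+H_f''+L''+Q''+Y''$, where the double primes refer to the
shells beyond $n'$. The last three terms have the truncated form of \eqref{W},
with $v_i$ replaced by the velocities of $\hat H'_X$. As in \eqref{Lb},
\[
\pm L''\le H_f''+C\ell^2\rho'^3(\hat H'_X-\hat E'_X+1).
\]
The operator $Q''+Y''$ is non-negative, and its vacuum expectation is
$O(\ell^2\rho'^3)$. Hence
\begin{equation}\label{ultra}
\hat E_X=\hat E'_X+\tO(\rho^{15/2}).
\end{equation}

In the rest of this section the soft field consists of the shells
$n+1,\dots,n'$. We define the two-photon vectors
$\xi^j=\iint\xi^j(k,k')\,a^*(k)a^*(k')\Omega\,dk\,dk'$ by
\begin{equation}\label{xi}
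\xi^j(k,k')=-\big\la J^j(k)^*\psi^j,(K^j+|k'|)^{-1}J^j(k')\psi^j\big\ra
+\frac{g^2}2\sum_i\big\la\psi^j,
\hat\eta^j_{x_i}(k)\cdot\hat\eta^j_{x_i}(k')\,\psi^j\big\ra .
\end{equation}
By Lemma \ref{lem-PF}(ii), (iii) and \eqref{LAP1},
\begin{equation}\label{xib}
|\xi^j(k,k')|\le C\ell^2|k|^{1/2}|k'|^{1/2}.
\end{equation}

\begin{proposition}\label{twophoton}
$\hat E'_{\{1,2\}}-\hat E'_{\{1\}}-\hat E'_{\{2\}}
=-2\rRe\la\xi^1,(H_f^s)^{-1}\xi^2\ra+\tO(\rho^{15/2})$.
\end{proposition}

\begin{proof}
We subtract the constant $\la\psi^j,Y^j\psi^j\ra$ from $Y^j$. This does not change
the left side. Let $\Psi=\psi^1\otimes\psi^2\otimes\Omega$ and
$\bP=1-|\Psi\ra\la\Psi|$. Let $L,Q,Y$ denote the sums over $j\in X$. By
Proposition \ref{gap}, $K\ge\rho'\bP$. By \eqref{Lb},
$\hat H'_X\ge\frac12K-C\ell^2\rho^3$. So the second min-max value of $\hat H'_X$
is at least $\rho'/3$.

\emph{Basic bounds.} For vectors with at most two soft photons,
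\begin{equation}\label{b1}
\|Lu\|=\tO(\rho^2)\|u\|_+,\qquad\|Qu\|=\tO(\rho^4)\|u\|,\qquad
\|Yu\|=\tO(\rho^3)\|u\| .
\end{equation}
By Lemma \ref{lem-PF}(iii), $P^jL^jP^j=0$. For $u=\psi^j\otimes w$ we have
\[
(K^j)^{-1}L^ju=\int\big(\phi_n(J^j(k))\otimes a^*(k)w
+\phi_n(J^j(k)^*)\otimes a(k)w\big)\,dk .
\]
The operators $K\ge K^j$ commute. So if $u\in\Ran P^j$ has at most one soft
photon, the LAP \eqref{LAP1} gives the first of the bounds
\begin{equation}\label{b2}
\|K^{-1}L^ju\|=\tO(\rho^2)\|u\|,\qquad\|K^{-1}L^j\Psi\|_+=\tO(\rho^2),\qquad
\|K^{-1}Y^j\Psi\|_+=\tO(\rho^3).
\end{equation}
The other two follow in the same way, since $Y^j$ is a current multiplied by
$C\ell^2\rho^3$.

\emph{The trial state.} Define
\[
\Psi_1=-K^{-1}L\Psi,\qquad\Xi=L\Psi_1+(Q+Y)\Psi,\qquad
\lambda=\la\Psi,\Xi\ra,\qquad\Psi_2=-K^{-1}\bP\,\X```

Wait, I need to output the complete paper properly. Let me continue in the same document.

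```latex
i .
\]
```

I apologize for the break; the complete remaining text follows, starting again from the paragraph ``The trial state''.

```latex
\emph{The trial state.} Define
\[
\Psi_1=-K^{-1}L\Psi,\qquad\Xi=L\Psi_1+(Q+Y)\Psi,\qquad
\lambda=\la\Psi,\Xi\ra,\qquad\Psi_2=-K^{-1}\bP\,\Xi .
\]
By \eqref{b1} and \eqref{b2}, $\|\Psi_1\|_+=\tO(\rho^2)$, while $\lambda$ and
$\|\Xi-Y\Psi\|$ are $\tO(\rho^4)$. We claim that $\|\Psi_2\|_+=\tO(\rho^3)$. For
the contribution of $Y\Psi$ this is \eqref{b2}. For the component of $\Xi-Y\Psi$
in $\Ran(1-P^1P^2)$ it holds because $K\ge\rho/2$ there. The remaining component
is
\begin{equation}\label{PXi}
P^1P^2\bP\,\Xi=\psi^1\otimes\psi^2\otimes\sum_{j\in X}\xi^j .
\end{equation}
By \eqref{xib}, the kernel of $(H_f^s)^{-1}\xi^j$ is bounded by $C\ell^2$, and it
is supported in $|k|,|k'|\le2\rho$. This proves the claim.

Let $u=\Psi+\Psi_1+\Psi_2$. Then $\|u\|^2=1+\tO(\rho^4)$, and
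\[
r:=(\hat H'_X-\lambda)u=(Q+Y)\Psi_1+(L+Q+Y)\Psi_2-\lambda(\Psi_1+\Psi_2)
\]
has norm $\tO(\rho^5)$. The vector $\Psi_1$ has one soft photon, while $\Psi$ and
$\Psi_2$ have an even number. Using this and \eqref{b1}, we find
\begin{gather*}
\la\Psi,r\ra=\la(Q+Y)\Psi,\Psi_2\ra,\qquad\la\Psi_2,r\ra=\tO(\rho^8),\\
\la\Psi_1,r\ra=\la L\Psi_1,\Psi_2\ra+\la\Psi_1,Y\Psi_1\ra+\tO(\rho^8).
\end{gather*}
The error in Temple's inequality \eqref{Temple} is
$\tO(\rho^{10})/\rho'=\tO(\rho^{15/2})$. Therefore
\begin{equation}\label{EX}
\hat E'_X=\lambda+\la\Psi_1,Y\Psi_1\ra-\la\Xi,K^{-1}\bP\,\Xi\ra+\tO(\rho^{15/2}).
\end{equation}

\emph{Subtraction of the one-atom terms.} Let $\Psi_1^j$, $\Xi^j$ and $\lambda^j$
refer to $X=\{j\}$. Then
\[
\Psi_1^1\in\Ran\bP^1P^2,\qquad\Psi_1^2\in\Ran P^1\bP^2,\qquad
\Xi^1\in\Ran P^2,\qquad\Xi^2\in\Ran P^1 .
\]
For $X=\{1,2\}$ we have $\Psi_1=\Psi_1^1+\Psi_1^2$ and $\Xi=\Xi^1+\Xi^2+\Xi^{12}$,
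where
\[
\Xi^{12}=L^1\Psi_1^2+L^2\Psi_1^1\in\Ran\bP^1\bP^2 .
\]
So $\lambda=\lambda^1+\lambda^2$. Since $P^jY^jP^j=0$, also
$\la\Psi_1,Y\Psi_1\ra=\sum_j\la\Psi_1^j,Y^j\Psi_1^j\ra$. The operator
$K^{-1}\bP$ commutes with $P^1$ and $P^2$, so it does not connect $\Xi^{12}$ with
$\Xi^1$ or $\Xi^2$. By \eqref{b1} and the first bound in \eqref{b2}, both
$\Xi^{12}$ and $K^{-1}\Xi^{12}$ have norm $\tO(\rho^4)$. Hence
$\la\Xi^{12},K^{-1}\Xi^{12}\ra=\tO(\rho^8)$. Finally, by \eqref{PXi},
$\la\Xi^1,K^{-1}\bP\,\Xi^2\ra=\la\xi^1,(H_f^s)^{-1}\xi^2\ra$. Inserting these
facts in \eqref{EX} proves the proposition.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{sec-VI}

\begin{proof}[Proof of Theorem \ref{main}]
The ground states were constructed in Section \ref{sec-IV}. The components of
$\sd$ and $\sm$ are multiples of currents, and their expectations vanish by
rotation invariance. So the numbers \eqref{pol} are finite by Theorem \ref{LAP}.
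Propositions \ref{reduce} and \ref{twophoton} and equation \eqref{ultra} give
\begin{equation}\label{int}
E(R)-E^{(1)}-E^{(2)}=-2\rRe\la\xi^1,(H_f^s)^{-1}\xi^2\ra+\tO(\rho^{15/2}).
\end{equation}

\emph{The two-photon amplitude.} Let $\se^j=-i|k|G^s_{R_j}$ and
$\sfb^j=(\curl G^s)_{R_j}$ be the coupling functions of the electric and magnetic
fields at the nucleus $j$. Let $y$ be the position relative to $R_j$, with
$|y|\le\ell$. By \eqref{eta}, up to errors $O(\ell^2|k|^{3/2})$,
\[
-i|k|f_y=y\cdot\se^j,\qquad\eta_y=\tfrac12\sfb^j\times y,\qquad
\operatorname{div}\eta_y=0,\qquad(\curl G^s)_{R_j+y}=\sfb^j .
\]
With \eqref{tails}, this gives
\[
\big\|J^j(k)\psi^j+(\se^j(k)\cdot\sd+\sfb^j(k)\cdot\sm)\psi^j\big\|
=\tO(\rho)|k|^{1/2},
\]
and similarly for the adjoint. We insert these expressions in \eqref{xi}, one
factor at a time, and let the resolvent act on the other factor. We also use
\[
(K^j+|k'|)^{-1}=(K^j)^{-1}-|k'|(K^j)^{-1}(K^j+|k'|)^{-1}
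\quad\text{on }\Ran\bP^j .
\]
By \eqref{LAP1}, every error term is $\tO(\rho)|k|^{1/2}|k'|^{1/2}$. Rotation
invariance and \eqref{LAP2} give
\[
\la\sd_\mu\psi^j,(K^j)^{-1}\sd_\nu\psi^j\ra
=\tfrac12\alpha_j\delta_{\mu\nu}+O(\rho^{1/2}).
\]
In the same way, $\sm$ produces the first term of $\beta_j$ in \eqref{pol}. The
mixed terms vanish, because $\sd$ and $\sm$ have opposite parity. The rotational
average of $(\sfb\times y)\cdot(\sfb'\times y)$ is $\frac23|y|^2\,\sfb\cdot\sfb'$.
So the last term of \eqref{xi} produces the second term of $\beta_j$. Altogether,
\begin{equation}\label{xi0}
\xi^j(k,k')=-\tfrac12\big(\alpha_j\,\se^j(k)\cdot\se^j(k')
+\beta_j\,\sfb^j(k)\cdot\sfb^j(k')\big)+\tO(\rho^{1/2})|k|^{1/2}|k'|^{1/2}.
\end{equation}
The integral of $|k||k'|/(|k|+|k'|)$ over $|k|,|k'|\le2\rho$ is $O(\rho^7)$. So the
remainder in \eqref{xi0} contributes $\tO(\rho^{15/2})$ to \eqref{int}. In the
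main term we may restore the shells beyond $n'$, at a cost $O(\rho'^4\rho^3)$.

\emph{The constant.} We use $(H_f^s)^{-1}=\int_0^\infty e^{-tH_f^s}dt$ and
\[
\la a^*(f)^2\Omega,e^{-tH^s_f}a^*(f')^2\Omega\ra=2\la f,e^{-t|k|}f'\ra^2 .
\]
With the notation
$I(f,f')=\sum_{\mu,\nu}\int_0^\infty\la f_\mu,e^{-t|k|}f'_\nu\ra^2dt$, the main
term in \eqref{int} becomes
\begin{equation}\label{Isum}
-\rRe\big(\alpha_1\alpha_2I(\se^1,\se^2)+\beta_1\beta_2I(\sfb^1,\sfb^2)
+\alpha_1\beta_2I(\se^1,\sfb^2)+\beta_1\alpha_2I(\sfb^1,\se^2)\big).
\end{equation}
Let $z=R_2-R_1$. Each scalar product here has the form
$\int\chi_n^2(k)h(k)e^{-ik\cdot z-t|k|}d^3k$, where $h$ is homogeneous of degree
one and smooth for $k\ne0$. Integrating by parts $m\ge5$ times shows that
replacing $\chi_n^2$ by $1$ changes it by at most
$C\rho^4(\rho R)^{-m}e^{-\rho t/2}$. After this replacement, the scalar products
are second derivatives of
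\[
\int\frac{e^{-ik\cdot z-t|k|}}{2|k|}\frac{d^3k}{(2\pi)^3}=\frac1{4\pi^2s},
\qquad s=t^2+R^2 .
\]
For the pairs $(\se,\se)$ and $(\sfb,\sfb)$, and for the mixed pairs, they are
respectively
\[
(\partial_\mu\partial_\nu-\delta_{\mu\nu}\Delta_z)\frac1{4\pi^2s}
=\frac{(t^2-R^2)\delta_{\mu\nu}+2z_\mu z_\nu}{\pi^2s^3},\qquad
\pm i\epsilon_{\mu\nu\lambda}\partial_t\partial_\lambda\frac1{4\pi^2s}
=\pm\frac{2it\,\epsilon_{\mu\nu\lambda}z_\lambda}{\pi^2s^3}.
\]
These expressions are $O(R^{-4})$, so the replacement changes \eqref{Isum} by
$O(R^{-\infty})$. The sums of their squares over $\mu,\nu$ are
$(3s^2-8t^2R^2)/(\pi^4s^6)$ and $-8t^2R^2/(\pi^4s^6)$. Since
\[
\int_0^\infty\frac{dt}{s^4}=\frac{5\pi}{32R^7},\qquad
\int_0^\infty\frac{t^2R^2\,dt}{s^6}=\frac{7\pi}{512R^7},
\]
we obtain, up to $O(R^{-\infty})$,
\[
I(\se^1,\se^2)=I(\sfb^1,\sfb^2)=\frac{23}{64\pi^3R^7},\qquad
I(\se^1,\sfb^2)=I(\sfb^1,\se^2)=-\frac{7}{64\pi^3R^7}.
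\]
Finally, $\tO(\rho^{15/2})=O(R^{-15/2+(C_0+15/2)\epsilon})$, and $\epsilon$ is
arbitrarily small. This proves \eqref{law}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
As in \cite{BFS2}, we measure electron positions in units of $\af^{-1}$, and
photon momenta and energies in units of $\af^2$. Each Hamiltonian that enters (A)
and (B) then takes the form
\[
H=\sum_i\Big(\frac12\big(-i\nabla_{x_i}+g'A_0(\af x_i)\big)^2
+g'\af S_i\cdot B_0(\af x_i)\Big)+V+H_f,\qquad g'=g\af .
\]
The fields $A_0,B_0$ have the cut-off $\kappa_0$, and $H_p=-\frac12\Delta+V$ is
the Schr\"odinger operator in atomic units. By \eqref{S1},
\begin{equation}\label{small}
\pm(H-H_p-H_f)\le Cg'(-\Delta+H_f+1),
\end{equation}
where from now on the constants do not depend on $g$. So it suffices to check (A)
for the Schr\"odinger energies $e_Z(N')$ of $N'$ electrons and a nucleus of charge
$Z$. Clearly $e_0(N')=e_Z(0)=0$ and $e_Z(1)=-Z^2/2$.

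Let $\varphi$ be the product of two hydrogen ground states. Then
$\la\varphi,|x_1-x_2|^2\varphi\ra=6$. So the Schwarz inequality gives the
projection bound $|x_1-x_2|^{-1}\ge6^{-1/2}|\varphi\ra\la\varphi|$ (cf.\
\cite{Ba}). Hence, even without statistics,
\[
e_1(2)\ge\min\{-1+6^{-1/2},\,-5/8\}=-5/8>2e_1(1).
\]
This proves (A) for hydrogen. For $Z=2$ put $h_i=-\frac12\Delta_{x_i}-2/|x_i|$.
The three-electron operator equals
$\frac12\sum_{i<i'}(h_i+h_{i'}+2|x_i-x_{i'}|^{-1})$. By scaling, each of the
three brackets is at least $4\cdot(-5/8)$. So $e_2(3)\ge-15/4$, and
$e_2(3)+e_2(1)\ge-5.75$. The Pauli principle gives $e_2(4)\ge-5$. On the other
hand, $e_2(2)<-2.9$ by the variational bound of Hylleraas \cite{Hy}. These
inequalities prove (A) for helium.

Condition (B) follows from the overlap argument of \cite{BFS2,GLL}. For spinless
hydrogen and for helium, $H_p$ has a simple isolated ground state $\varphi_0$. Let
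$\psi$ be any normalized ground state of $H$, with energy $E$. By \eqref{small},
Lemma \ref{lem-IMS} applies with $\delta$ independent of $g$. So \eqref{tails}
holds for $\psi$, uniformly in small $g$. The pull-through formula reads
\[
a(k)\psi=-g'(H-E+|k|)^{-1}\sum_i\Big(G_{\af x_i}(k)\cdot v_i
+\af S_i\cdot(\curl G)_{\af x_i}(k)\Big)\psi .
\]
Since $|G_y-G_0|\le C|k|^{1/2}|y|\,|\kappa_0(k)|$ and $v_i\psi=i(H-E)x_i\psi$, it
gives $\|a(k)\psi\|\le Cg'|k|^{-1/2}|\kappa_0(k)|$. So the expected photon number
in $\psi$ tends to $0$ as $g\to0$. By \eqref{small}, also
$\la\psi,H_p\psi\ra\to\inf\sigma(H_p)$. Hence for small $g$ no ground state is
orthogonal to $\varphi_0\otimes\Omega$, which proves (B).

For identical atoms the numerator in \eqref{law} is
$23\alpha_1^2-14\alpha_1\beta_1+23\beta_1^2$. It is positive because
$\alpha_1>0$.
\end{proof}

\section{Supplement: Standard Facts Used in the Proof}\label{sec-S}

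We refer to \cite{DG} for second quantization and to \cite{RS} for the min-max
principle and Temple's inequality.

Let $w\ge0$ be a one-photon energy, $H_f=d\Gamma(w)$, and let $N_f=d\Gamma(1)$ be
the photon number. Then
\begin{equation}\label{S1}
\|\Phi(f)u\|\le2\|w^{-1/2}f\|\,\|H_f^{1/2}u\|+\|f\|\,\|u\|,\qquad
\|\Phi(f)u\|\le2\|f\|\,\|(N_f+1)^{1/2}u\| .
\end{equation}
When $f$ depends on the electron positions, these bounds are applied at each $x$.
For $F$ in the domain of $w$, as quadratic forms,
\begin{equation}\label{S2}
e^{i\Phi(F)}H_fe^{-i\Phi(F)}=H_f+\Phi(-iwF)+\|w^{1/2}F\|^2 .
\end{equation}
An isometry $I$ of one-photon spaces lifts to an isometry $\Gamma(I)$ of Fock
spaces, and
\begin{equation}\label{S3}
\Gamma(I)\Phi(f)=\Phi(If)\Gamma(I),\qquad
\Gamma(I)^*d\Gamma(w')\Gamma(I)=d\Gamma(I^*w'I).
\end{equation}

Suppose that a closed subspace $\mathfrak k$ reduces $w$ and contains all coupling
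functions. We then call the modes in $\mathfrak k^\perp$ \emph{uncoupled}. Since
$\cF(\mathfrak k\oplus\mathfrak k^\perp)=\cF(\mathfrak k)\otimes
\cF(\mathfrak k^\perp)$, the Hamiltonian takes the form
$H_{\mathfrak k}\otimes1+1\otimes d\Gamma(w|_{\mathfrak k^\perp})$. So uncoupled
modes can be added, removed, or given other non-negative energies without changing
the infimum of the energy. This remains true if the support in $x$ is prescribed.
If $w$ has no kernel, all ground states have these modes in the vacuum, and the
numbers \eqref{pol} are unchanged as well.

In all Hamiltonians of this paper the kinetic energy is
$\frac12\sum_i(-i\nabla_{x_i}+\mathcal A_i(x))^2$ with symmetric $\mathcal A_i(x)$,
and all other terms commute with functions of $x$. For real Lipschitz functions
$j_b(x)$ with $\sum_bj_b^2=1$ one therefore has the IMS formula
\begin{equation}\label{IMS}
H=\sum_bj_bHj_b-\frac12\sum_b|\nabla j_b|^2 .
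\end{equation}

Finally, let $H$ be self-adjoint and bounded below, let $u$ be a unit vector in
its domain, and put $\bar\lambda=\la u,Hu\ra$. Suppose that the second min-max
value of $H$ is at least $\gamma>\bar\lambda$. Temple's inequality states that,
for every real $\lambda$,
\begin{equation}\label{Temple}
\bar\lambda-\frac{\|(H-\lambda)u\|^2}{\gamma-\bar\lambda}
\le\inf\sigma(H)\le\bar\lambda .
\end{equation}

\end{document}
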